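\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\au}{\underline{a}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\si}{\sigma}
\newcommand{\h}{\hbar}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
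\newtheorem{prop}[lem]{Proposition}
\newtheorem{dfn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}
\numberwithin{lem}{section}

\begin{document}

\title[Spin Ruijsenaars difference operators]{Difference operators for the elliptic spin Ruijsenaars--Schneider system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We quantize the elliptic spin Ruijsenaars--Schneider system of Krichever and Zabrodin, for any numbers of particles and spin components, by a complete family of explicit commuting scalar difference operators.
\end{abstract}

\maketitle

\section{Introduction}

The \textit{spin Ruijsenaars--Schneider system} \cite{KZ} describes the poles of elliptic solutions of the non-abelian two-dimensional Toda chain. It consists of $N$ particles on an elliptic curve, each carrying a spin with $r$ components. For $r=1$ it is quantized by the Ruijsenaars operators \cite{R}, the elliptic analogs of Macdonald's operators. For $r>1$ it was found as a system of differential equations with a Lax pair, and its quantization is an open problem, recorded for instance in \cite{MZ}.

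Recent work of Arutyunov, Hardi and Klabbers \cite{AH1,AHK} quantizes the rational and trigonometric degenerations. In the elliptic case, the Coulomb branch of the cyclic quiver leads to a \textit{deformation} of the Krichever--Zabrodin equations, with dynamical inhomogeneities that break the spin symmetry \cite{AH3,AHP}. To our knowledge, no quantization of the original elliptic system for general $N$ and $r$ has been given.

In this paper we construct one. We define $d=Nr-\binom r2$ commuting scalar difference operators in $d$ variables, whose symbols are the $d$ independent integrals of Krichever and Zabrodin, and the first of which generates their flow (Theorem~\ref{T:main}). We also show that the entries of our quantum Lax matrix generate a flat deformation of the ring of functions on matrices of rank at most $r$, and we find its defining relations (Theorem~\ref{T:flat}).

Our method is the one by which Orr and Shimozono \cite{OS} found the wreath Macdonald operators: take a shuffle element with one variable at each vertex of the cyclic quiver, and turn it into a difference operator in finitely many variables by iterated residues. We add two ingredients: (i) a shuffle element in which the spectral parameter is replaced by one of the integration variables, and (ii) the staircase dimension vector $(N,N-1,\dotsc,N-r+1)$. The first produces the Lax matrix of \cite{KZ}. The second reaches an open subset of its phase space with exactly as many variables as there are integrals.

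\section{Ruijsenaars operators}

\subsection{Theta functions}
Fix a lattice $\Lambda\subset\C$ with Weierstrass functions $\si$ and $\zeta=\si'/\si$, and put $\phi(u,z)=\si(u+z)/\si(u)\si(z)$. We write $x_{ij}=x_i-x_j$. A \textit{theta function of degree $n$ and norm $A$} is an entire function of $z$ with the quasi-periodicity of $\prod_{l=1}^n\si(z-a_l)$, where $\sum a_l=A$. These functions form a space of dimension $n$. A nonzero one has $n$ zeros modulo $\Lambda$, and their sum is $A$ modulo $\Lambda$. We use two classical identities:
\begin{gather}
\label{E:zeta}
\zeta(a)+\zeta(b)+\zeta(c)-\zeta(a+b+c)=\frac{\si(a+b)\si(b+c)\si(c+a)}{\si(a)\si(b)\si(c)\si(a+b+c)},\\
\label{E:frob}
\det\big(\phi(u_a-v_b,z)\big)=\frac{\si(z+\sum u_a-\sum v_a)}{\si(z)}\cdot\frac{\prod_{a<b}\si(u_a-u_b)\si(v_b-v_a)}{\prod_{a,b}\si(u_a-v_b)}.
\end{gather}

\subsection{Origins}
Let $\h$ be a variable and let $\sT_x$ be the shift $x\mapsto x+\h$. Coefficients of difference operators are meromorphic and are always written on the left. If they are regular along $\h=0$, the \textit{symbol} of the operator is obtained by setting $\h=0$ and replacing each $\sT_x$ by a momentum $P_x\in\C^\times$. The symbol of $\h^{-1}[\mathsf F,\mathsf G]$ is the Poisson bracket of the symbols, for the canonical bracket $\{P_x,x\}=P_x$.

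Fix $\eta\in\C$ such that $n\eta\notin\Lambda$ for $1\le n\le N$. The \textit{Ruijsenaars operator} is
\begin{align}\label{E:Ruij}
\sum_{i=1}^N\prod_{b\ne i}\frac{\si(x_{ib}-\eta)}{\si(x_{ib})}\cdot\sT_{x_i}.
\end{align}
Our model is the following result.

\begin{thm}[\cite{R}]
The operator \eqref{E:Ruij} is the first of $N$ explicit commuting difference operators in $N$ variables whose symbols are functionally independent.
\end{thm}

\section{The spin Ruijsenaars--Schneider system}

\subsection{The equations of Krichever and Zabrodin}
Attach a vector $a_i\in\C^r$ and a covector $b_i$ to the particle $x_i$. The particles interact through the matrix $f_{ij}=b_ia_j$, which has rank at most $r$. With $V(x)=\zeta(x)-\zeta(x+\eta)$, the equations of motion are \cite{KZ,Sol}
\begin{align}\label{E:KZ}
\dot x_i=f_{ii},\qquad
\dot f_{ij}=\sum_{k\ne j}f_{ik}f_{kj}V(x_{jk})-\sum_{k\ne i}f_{ik}f_{kj}V(x_{ki}).
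\end{align}
We may assume that $1\le r\le N$. The phase space $\cP_{N,r}$ consists of pairs $(x,f)$ with $\operatorname{rank}f\le r$ and $x_{ij},x_{ij}-\eta\notin\Lambda$ for $i\ne j$, modulo conjugation of $f$ by diagonal matrices. It has dimension $2Nr-r^2+1$.

Up to a scalar factor, a diagonal conjugation and a shift of $z$, the Lax matrix of \cite{KZ} is
\begin{align}\label{E:Lax}
L_{ij}(z)=f_{ij}\,\phi(x_{ij}-\eta,z).
\end{align}
It has a simple pole at $z=0$ with residue $f$. Hence $\tr\wedge^nL(z)$ has a pole of order at most $\min(n,r)$. The \textit{Krichever--Zabrodin integrals} are its polar coefficients
\begin{align*}
I_{n,m}=[z^{-m}]\tr\wedge^nL(z),\qquad 1\le n\le N,\quad 1\le m\le\min(n,r).
\end{align*}
There are $d=Nr-\binom r2$ of them.

\subsection{The quantization problem}
Hamiltonian descriptions of the rational and trigonometric systems were given in \cite{AF} and \cite{CF,AO}; see \cite{AH2} for their relation to the cyclic quiver. Krichever \cite{K} proved that the elliptic system is Hamiltonian, for a form defined by spectral data, and Soloviev \cite{Sol} computed this form for $N=2$. Matushko and Zotov \cite{MZ} constructed commuting elliptic operators with matrix coefficients, which define an anisotropic spin model.

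By a quantization we mean a family of commuting operators whose symbols are all the integrals $I_{n,m}$, written in canonical variables in which $\tr f$ generates \eqref{E:KZ}.

\begin{rem}
As in \cite{Sol}, our observables are functions of $(x,f)$, that is, invariants of the $GL_r$ symmetry of the spins. We do not quantize the separate components of $a_i$ and $b_i$, which are recovered classically from a solution of \eqref{E:KZ} by linear differential equations. We also do not treat Hilbert space questions.
\end{rem}

\section{Spin Ruijsenaars difference operators}

\subsection{Variables and paths}
We cut the cyclic quiver with $r$ vertices at the vertex $0$, obtaining a chain with vertices $0,1,\dotsc,r$. Given a dimension vector $N_\bullet=(N_0,\dotsc,N_r)$, we place variables $x^{(k)}_1,\dotsc,x^{(k)}_{N_k}$ at vertex $k$, and we abbreviate $x_i=x^{(0)}_i$ and $y_j=x^{(r)}_j$. Unless stated otherwise,
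\begin{align}\label{E:stair}
N_\bullet=(N,N-1,\dotsc,N-r+1,N).
\end{align}

A \textit{path} $\au=(a_0,\dotsc,a_r)$ selects one variable $\sX^{(k)}=x^{(k)}_{a_k}$ at each vertex. Put
\begin{align*}
\sA_{\au}=\prod_{k=1}^r\prod_{\substack{b=1\\b\ne a_k}}^{N_k}\frac{\si(\sX^{(k-1)}-x^{(k)}_b)}{\si(\sX^{(k)}-x^{(k)}_b)},\qquad
\sT_{\au}=\prod_{k=0}^r\sT_{\sX^{(k)}}.
\end{align*}
A function $F(w^{(0)},\dotsc,w^{(r)})$ then gives a matrix of difference operators
\begin{align}\label{E:op}
[F]_{ij}=\sum_{\au\,:\,a_0=i,\ a_r=j}F(\sX^{(0)},\dotsc,\sX^{(r)})\cdot\sA_{\au}\cdot\sT_{\au}.
\end{align}

Suppose that each term of an operator shifts $x_j$ and $y_j$ equally, for all $j$. Its \textit{closure} is obtained by setting $y_j=x_j+\eta$ and replacing $\sT_{x_j}\sT_{y_j}$ by $\sT_{x_j}$; none of our coefficients has a pole on this locus. Closure respects products. A closed operator acts on the variables at the vertices $0,\dotsc,r-1$, and there are exactly $d$ of these.

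\subsection{Difference operators}
Our shuffle element is
\begin{align}\label{E:F}
F_\star=\frac{1}{\si(w^{(0)})}\prod_{k=1}^r\si\big(w^{(r)}+w^{(k-1)}-w^{(k)}\big).
\end{align}

\begin{dfn}
Let $\st_{ij}=[F_\star]_{ij}$ and $\sL_{ij}(z)=\si(z+x_i-y_j)\,\st_{ij}$. For $I=\{i_1<\dotsb<i_n\}$ and $J=\{j_1<\dotsb<j_n\}$, define the quantum minor
\begin{align*}
\sL_{IJ}(z)=\sum_{\pi\in\fS_n}\sgn(\pi)\,\sL_{i_{\pi(1)}j_1}(z)\,\sL_{i_{\pi(2)}j_2}(z+\h)\dotsm\sL_{i_{\pi(n)}j_n}(z+(n-1)\h).
\end{align*}
For $1\le n\le N$, the spin Ruijsenaars operator $\sM_n(z)$ is the closure of $\sum_{|J|=n}\sL_{JJ}(z)$.
\end{dfn}

Thus $\sM_1(z)=\si(z-\eta)\sH$, where the \textit{Hamiltonian} $\sH$ is the closure of $\sum_i\st_{ii}$. Let $t_{ij}$ be the symbol of $\st_{ij}$, and put
\begin{align}\label{E:f}
f_{ij}=\frac{\si(y_j-x_i)}{\si(\eta)}\,t_{ij}.
\end{align}
Setting $y_j=x_j+\eta$ and $P_{y_j}=1$, we obtain a map $\Phi=(x,f)$ on the canonical phase space of dimension $2d$.

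\begin{thm}\label{T:main}
For all $1\le r\le N$ the following hold.
\begin{enumerate}
\item $[\sM_n(z),\sM_m(z')]=0$ for all $n,m,z,z'$.
\item The quotient $\sM_n(z)/\prod_{k=r}^{n-1}\si(z+k\h)$ is entire in $z$. It is a linear combination, with coefficients depending only on $z$ and $\h$, of its first $\min(n,r)$ Taylor coefficients $\sM_{n,p}$ at $z=0$.
\item The map $\Phi$ takes values in $\cP_{N,r}$ and is a submersion at a generic point. It carries the Hamiltonian flow of the symbol of $\sH$ to the flow \eqref{E:KZ}. The symbol of $\sM_n(z)$ is the pullback of $(-\si(\eta)\si(z))^n\tr\wedge^nL(z)$.
\item The $d$ commuting operators $\sM_{n,p}$ in $d$ variables have functionally independent symbols, which span the same space as the pullbacks of the $I_{n,m}$.
\end{enumerate}
\end{thm}

The auxiliary variables can be removed from the description. Let $\cR$ be the ring of meromorphic functions of $(x,y,\h)$ which are regular along $\h=0$. It is a discrete valuation ring, whose residue field $\cR_0$ consists of the meromorphic functions of $(x,y)$. Let $\cA$ be the algebra of operators generated by $\cR$ and the $\st_{ij}$.

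\begin{thm}\label{T:flat}
The algebra $\cA$ is a free $\cR$-module, and $\cA/\h\cA$ is the quotient of $\cR_0[f_{ij}]$ by the minors of size $r+1$. A complete set of relations consists of the rule that $\st_{ij}$ shifts $x_i$ and $y_j$ by $\h$, together with the following, where $i\ne k$, $j\ne l$ and $|I|=|J|=r+1$:
\begin{gather}
\label{E:R1}
\st_{ij}\st_{kj}=\st_{kj}\st_{ij},\qquad
\si(y_{jl}+\h)\,\st_{ij}\st_{il}=\si(y_{jl}-\h)\,\st_{il}\st_{ij},\\
\label{E:R2}
\frac{\si(y_{jl}-\h)}{\si(y_{jl})}\st_{il}\st_{kj}-\frac{\si(x_{ik}+\h)}{\si(x_{ik})}\st_{kj}\st_{il}
=\frac{\si(\h)\si(x_{ik}-y_{jl})}{\si(x_{ik})\si(y_{jl})}\st_{ij}\st_{kl},\\
\label{E:R3}
\sL_{IJ}(-r\h)=0.
\end{gather}
\end{thm}

\begin{ex}
Let $N=r=2$. The variables are $x_1,x_2$ and $w=x^{(1)}_1$. Writing $\{i,\bar\imath\}=\{1,2\}$ and $\gamma=x_1+x_2-w+\eta$, we have
\begin{align*}
\sH=\sum_{i=1}^2\frac{\si(w)\si(x_i-\gamma)}{\si(x_i)}\cdot\frac{\si(x_i-x_{\bar\imath}+\gamma)}{\si(x_i-x_{\bar\imath})}\cdot\sT_{x_i}\sT_w.
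\end{align*}
The function $\gamma$ commutes with $\sH$, and the first fraction can be removed by a gauge transformation. What remains is \eqref{E:Ruij} with a conserved quantity in place of the coupling constant. This agrees with the classical result of \cite{Sol}.
\end{ex}

\begin{rem}
In general the $r-1$ differences $\sum_ax^{(k)}_a-\sum_ax^{(k-1)}_a$, for $1\le k<r$, commute with all $\sM_n(z)$. Fixing them leaves $Nr-\binom{r+1}2+1$ variables. This is the genus of the spectral curve \cite[Lemma 3.1]{KZ}.
\end{rem}

\subsection{Recovering ordinary Ruijsenaars operators}
When $r=1$ there are no inner vertices and $F_\star=1$. Hence
\begin{align*}
\st_{ij}=\prod_{b\ne j}\frac{\si(x_i-y_b)}{\si(y_j-y_b)}\cdot\sT_{x_i}\sT_{y_j},
\end{align*}
and $\sH$ is \eqref{E:Ruij}. In this case $\sL(z)$ is the face form of Hasegawa's $L$-operator \cite{Has}.

\subsection{Relation to wreath Macdonald operators}
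In the operators of \cite{OS}, a term selecting a variable at every vertex has as its coefficient a trigonometric form of $\sA_{\au}$, multiplied by a function of the selected variables alone. We keep this shape and change the function. Products are computed by iterated residues, as in \cite{OS,OSW}. Our shifts, however, do not move variables between vertices. In this respect Lemma~\ref{L:res} below is an elliptic form of Tsymbaliuk's homomorphism \cite{T}, for the shuffle product of Feigin and Odesskii \cite{FO}.

The obvious elliptic choice of shuffle element is
\begin{align*}
F_z=\prod_{k=1}^r\si(z+w^{(k-1)}-w^{(k)}),\qquad \sK_{ij}(z)=[F_z]_{ij}.
\end{align*}
The matrix $\sK(z)$ is a product of $r$ operators of Hasegawa's type. Its entries have degree $r$ in $z$, whereas those of $\si(z)L(z)$ have degree one. The element $F_\star$ comes from the substitution $z=w^{(r)}$.

\subsection{Relation to elliptic quantum groups}
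Up to conventions, \eqref{E:R1} and \eqref{E:R2} define the small elliptic quantum group of Tarasov and Varchenko \cite{TV}. The passage from these relations to the exchange relation for $\sL(z)$ is their evaluation morphism. Algebras of this kind were proposed in connection with spin systems in \cite{SZ}. The passage from an exchange relation to commuting traces is the fusion argument of \cite{Has,FV}; see also \cite{RST}. We include proofs of both steps in our conventions. The new steps are the realization of these relations through $F_\star$ (Proposition~\ref{P:RLL}), its quantum rank condition (Proposition~\ref{P:rank}), and the sufficiency of the staircase (Proposition~\ref{P:dom}).

\section{The proof}

In \S\S\ref{SS:res}--\ref{SS:rank} the dimension vector is arbitrary, subject to $N_0=N_r$.

\subsection{Iterated residues}\label{SS:res}
The \textit{positions} of a word $\bi=(i_1,\dotsc,i_n)$ at vertex $k$ are
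\begin{align*}
w_m(\bi)=x^{(k)}_{i_m}+\h\cdot\#\{l<m:i_l=i_m\},\qquad 1\le m\le n.
\end{align*}
As a set they depend only on the \textit{content} of $\bi$, meaning its multiset of letters. Put $\rho(u)=\si(u-\h)/\si(u)$. An ordering $(v_1,\dotsc,v_n)$ of this set comes from a word if and only if $\prod_{l<m}\rho(v_l-v_m)\ne0$. Define
\begin{align*}
B(u;v)&=\prod_{l<m}\si(u_m-v_l-\h)\,\si(u_l-v_m)\,\rho(v_l-v_m),\\
F_1*\dotsm*F_n&=\operatorname{Sym}\ \prod_{m=1}^nF_m(w^{(0)}_m,\dotsc,w^{(r)}_m)\prod_{k=1}^rB(w^{(k-1)};w^{(k)}),
\end{align*}
where $\operatorname{Sym}$ sums over the permutations of $w^{(k)}_1,\dotsc,w^{(k)}_n$ at each inner vertex $0<k<r$. This shuffle product does not depend on $N_\bullet$.

\begin{lem}\label{L:res}
Let $\nu$ assign a content of size $n$ to each vertex, with those of $\bi$ and $\bj$ at the two ends, and let $\sT^\nu$ be the corresponding shift. The coefficient of $\sT^\nu$ in $[F_1]_{i_1j_1}\dotsm[F_n]_{i_nj_n}$ is $C_\nu\cdot(F_1*\dotsm*F_n)(w)$. Here $w^{(0)}=w(\bi)$, $w^{(r)}=w(\bj)$, the other $w^{(k)}$ are the positions determined by $\nu$, and $C_\nu$ is a nonzero function depending only on $\nu$ and $N_\bullet$.
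\end{lem}

\begin{proof}
A choice of $n$ paths is a choice of a word at each vertex. Let $u$ and $v$ be the positions of the words at $k-1$ and $k$, and let $Y(w)=\prod_b\si(w-x^{(k)}_b)$. The first $m-1$ shifts replace $Y(w)$ by
\begin{align*}
Y_m(w)=Y(w)\prod_{l<m}\frac{\si(w-v_l-\h)}{\si(w-v_l)}.
\end{align*}
The edge from $k-1$ to $k$ therefore contributes
\begin{align*}
\prod_{m=1}^n\Res_{w=v_m}\frac{Y_m(u_m)}{\si(u_m-w)Y_m(w)}
=\frac{B(u;v)}{\prod_{l,m}\si(u_m-v_l)}\prod_m\frac{Y(u_m)}{Y(v_m)}\prod_{l\ne m}\frac{\si(v_m-v_l)}{\si(v_m-v_l-\h)},
\end{align*}
where the $n$ factors $\si(0)$ in the denominator on the right are deleted. Everything there except $B(u;v)$ depends only on the contents. Finally, orderings which do not come from words contribute zero to $\operatorname{Sym}$.
\end{proof}

\subsection{The exchange relation}
Put
\begin{align*}
\alpha_s(u)=\frac{\si(\h)\si(u-s)}{\si(u)},\qquad\beta_s(u)=\frac{\si(s)\si(u+\h)}{\si(u)}.
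\end{align*}
Let $s_k$ exchange the places $k$ and $k+1$ in a word. Define a matrix $R_k(s)$, indexed by words at a given vertex, as follows. With $u=w_k(\bi)-w_{k+1}(\bi)$, its $(\bi,\bi)$ entry is $\alpha_s(u)$, and its $(\bi,s_k\bi)$ entry is $\beta_s(u)$ if $s_k\bi\neq\bi$. The other entries vanish. These are the face weights of type $A^{(1)}$. They satisfy the Yang--Baxter equation \cite{JMO} (see also \cite{Has}):
\begin{align}\label{E:YB}
R_k(s)R_{k+1}(s+s')R_k(s')=R_{k+1}(s')R_k(s+s')R_{k+1}(s).
\end{align}
Also, $R_k$ and $R_l$ commute for $|k-l|>1$. Since $R_k(0)=\si(\h)\cdot\mathrm{id}$, the matrix $R_k(s)$ is invertible for generic $s$. We write $R^x$ and $R^y$ for the matrices at the vertices $0$ and $r$.

For $\bz=(z_1,\dotsc,z_n)$ let $\sL(\bz)$ be the matrix with entries $\sL_{i_1j_1}(z_1)\dotsm\sL_{i_nj_n}(z_n)$, and define $\sK(\bz)$ likewise. When such a matrix is multiplied on either side by a matrix of functions, \textit{the functions are placed to the left of the operators}.

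\begin{prop}\label{P:RLL}
The relations \eqref{E:R1} and \eqref{E:R2} hold, and
\begin{align}\label{E:RLL}
R^x_k(z_k-z_{k+1})\,\sL(\bz)=\sL(s_k\bz)\,R^y_k(z_k-z_{k+1}).
\end{align}
\end{prop}

\begin{proof}
It suffices to take $\bz=(z,z')$, since earlier factors produce exactly the shifts in the definition of the positions. Let $s=z-z'$.

\textit{Step 1: \eqref{E:RLL} holds for $\sK$.} Put
\begin{align*}
b_{z,z'}(u,u';v,v')=\si(u-v+z)\si(u'-v'+z')\si(u'-v-\h)\si(u-v'),
\end{align*}
and write $c=u-u'$ and $e=v-v'$. We claim that
\begin{multline}\label{E:edge}
\alpha_s(c)b_{z,z'}(u,u';v,v')+\beta_s(c)b_{z,z'}(u',u;v,v')\\
=\alpha_s(e)b_{z',z}(u,u';v,v')+\beta_s(e)b_{z',z}(u,u';v',v).
\end{multline}
The residues at $u=u'$ cancel, so both sides are theta functions of $u$ of degree $2$ and norm $v+v'-z'$. At $u=v'$ the $\alpha$-terms vanish, and both $\beta$-terms equal
\begin{align*}
-\si(s)\si(z')\si(e+\h)\si(u'-v+z)\si(u'-v'-\h).
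\end{align*}
At $u=v'-z'$ the $\beta$-terms vanish, and both $\alpha$-terms equal
\begin{align*}
\si(\h)\si(z')\si(e-s)\si(u'-v'+z)\si(u'-v-\h).
\end{align*}
The sum of these two points is not the norm, so \eqref{E:edge} follows.

Let $E_{z,z'}$ be the matrix with entries $b_{z,z'}(u,u';v,v')\rho(e)$, where $(u,u')$ and $(v,v')$ are the positions of words of given contents at two adjacent vertices. The function $\beta_s(e)\rho(e)$ is even in $e$, and $\beta_s(-\h)=0$. Hence \eqref{E:edge} says that $R_1(s)E_{z,z'}=E_{z',z}R_1(s)$. By Lemma~\ref{L:res}, the coefficient of $\sT^\nu$ in $\sK(z,z')$ is $C_\nu$ times a product of $r$ such matrices. This proves Step 1.

\textit{Step 2: the substitution.} Let $(u,u')$ and $(v,v')$ be the positions of the words $(i,k)$ and $(j,l)$ at the two ends, where letters may now repeat. By definition,
\begin{align*}
\si(u)\si(u')\,\st_{ij}\st_{kl}=\sK_{ij}(z)\sK_{kl}(z')\big|_{z=v,\ z'=v'}.
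\end{align*}
Substitute $z=v$ and $z'=v'$ in the coefficients of the corresponding entry of the identity in Step 1. Then $s=e$, and the diagonal entry $\alpha_e(e)$ of $R^y$ vanishes. In each remaining term the spectral parameters are the positions of the column word. We obtain
\begin{align}\label{E:three}
\alpha_e(c)\,\st_{ij}\st_{kl}+\beta_e(c)\,\st_{kj}\st_{il}-(1-\delta_{jl})\,\si(e-\h)\,\st_{il}\st_{kj}=0.
\end{align}
Here $c=-\h$ if $i=k$, and $e=-\h$ if $j=l$. These two cases give \eqref{E:R1}, and the case $i\ne k$, $j\ne l$ gives \eqref{E:R2}.

\textit{Step 3: \eqref{E:RLL} holds for $\sL$.} The same entry of the difference of the two sides is
\begin{align*}
&\big(\alpha_s(c)\si(z+u-v)\si(z'+u'-v')-\alpha_s(e)\si(z'+u-v)\si(z+u'-v')\big)\st_{ij}\st_{kl}\\
&\qquad+\si(z+u'-v)\si(z'+u-v')\big(\beta_s(c)\st_{kj}\st_{il}-(1-\delta_{jl})\beta_s(-e)\st_{il}\st_{kj}\big).
\end{align*}
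Its coefficients are theta functions of $z$ of degree $2$ and norm $z'+v-u'$. It vanishes at $z=z'$. At $z=z'+e$ it is $\si(z'+u-v')\si(z'+u'-v')$ times the left side of \eqref{E:three}. For generic $z'$ the sum of these two zeros is not the norm, so it vanishes identically.
\end{proof}

\subsection{Commutativity}
Take
\begin{align*}
\bz=(z,z+\h,\dotsc,z+(n-1)\h,\ z',z'+\h,\dotsc,z'+(m-1)\h).
\end{align*}
Let $W_{n,m}$ be the space of row vectors, indexed by words, which are antisymmetric in the first $n$ places and in the last $m$ places. Each $2\times2$ block of $R_k(\h)$ has two equal nonzero rows, and each $1\times1$ block is $\si(2\h)$. Thus $W_{n,m}$ is the common left kernel of the $R_k(\h)$ with $k\ne n$.

For such $k$, \eqref{E:RLL} gives $\sL(\bz)R_k^y(\h)=R_k^x(\h)\sL(s_k\bz)$. So right multiplication by $\sL(\bz)$ preserves these antisymmetries. In the standard basis of $W_{n,m}$, indexed by pairs of subsets, its matrix entries are $\sL_{II'}(z)\sL_{JJ'}(z')$.

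Let $\tau$ be the permutation exchanging the two blocks. Iterating \eqref{E:RLL} along a reduced word for $\tau$ gives
\begin{align}\label{E:fused}
R^x_\tau(\bz)\,\sL(\bz)=\sL(\tau\bz)\,R^y_\tau(\bz),
\end{align}
where $R_\tau(\bz)$ preserves contents and is invertible for generic $z-z'$. For $k\ne n$ we have $\tau s_k=s_{k'}\tau$ with $k'\ne m$, and the lengths add. By \eqref{E:YB},
\begin{align*}
R_\tau(\bz)R_k(\h)=R_{k'}(\h)R_\tau(s_k\bz).
\end{align*}
Hence right multiplication by $R_\tau(\bz)$ maps $W_{m,n}$ isomorphically to $W_{n,m}$, and \eqref{E:fused} restricts to these spaces.

Take a block of the restricted identity in which rows and columns have the same content, and pass to closures. Then $R^y_\tau=R^x_\tau$, because the entries depend only on differences. So the blocks of $\sL(\bz)$ and $\sL(\tau\bz)$ have equal traces. Summing over contents gives $\sM_n(z)\sM_m(z')=\sM_m(z')\sM_n(z)$, which is Theorem~\ref{T:main}(1).

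\subsection{The rank condition}\label{SS:rank}

\begin{prop}\label{P:rank}
If $|I|=|J|=n$ and $r\le k\le n-1$, then $\sL_{IJ}(-k\h)=0$.
\end{prop}

\begin{proof}
Antisymmetrizing first over the $r+1$ consecutive factors with arguments $-r\h,\dotsc,0$, we reduce to $n=r+1$ and $k=r$.

We may also assume that $N_\bullet=(n,\dotsc,n)$. Indeed, by Lemma~\ref{L:res}, the coefficients of these minors for all $N_\bullet$ are multiples of values of one function, a shuffle product antisymmetrized in $w^{(0)}$. For $N_\bullet=(n,\dotsc,n)$, the coefficient of the product of all the shifts is a nonzero multiple of this function at independent variables.

There is now a single minor $\sD=\sL_{IJ}(-r\h)$. Suppose that $\sD\ne0$, and let $D\ne0$ be the symbol of $\h^{-p}\sD$ for the appropriate $p\geq0$. Put $\chi_k=x^{(k)}_n-x^{(k-1)}_n$, and let $Z$ be the locus $\chi_1=\dotsb=\chi_r=0$. All coefficients below are regular at a generic point of $Z$, for $\h$ near $0$.

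\textit{(a) $D$ vanishes on $Z$.} On $Z$ we have $\sA_{\au}=0$ whenever $a_{k-1}=n\ne a_k$ for some $k$. So a contributing path which ends at $j\ne n$ avoids the index $n$, and its shift preserves $Z$. Apply this in turn to the first $n-1$ factors of a term of $\sD$. It follows that the last factor is $\sL_{nn}(0)=\si(x_n-y_n)\st_{nn}$, evaluated at a point of $Z$, and this is zero.

\textit{(b) The zero set of $D$ is invariant under certain flows.} Apply the restriction of \eqref{E:fused} with $m=1$, $z=-r\h$ and generic $z'$. The basis vectors of $W_{n,1}$ have distinct contents, so $R_\tau$ is diagonal, with entries $c_i$ say. Therefore
\begin{align*}
c_i(x)\,\sD\,\sL_{ij}(z')=c_j(y)\,\sL_{ij}(z')\,\sD.
\end{align*}
At $\h=0$ we have $R_k(s)=\si(s)s_k$, so $c_i(x)/c_j(y)=1+O(\h)$. Thus the symbol $\ell_{ij}$ of $\sL_{ij}(z')$ satisfies $\{\ell_{ij},D\}=\kappa_{ij}D$, with $\kappa_{ij}$ regular at a generic point of $Z$. Near such a point the Hamiltonian flow of $\ell_{ij}$ preserves the zero set of $D$.

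\textit{(c) The flows of $\ell_{1n},\dotsc,\ell_{rn}$ are transverse to $Z$.} On $Z$, the bracket $\{\ell_{in},\chi_k\}$ is the contribution to $\ell_{in}$ of the paths which first take the index $n$ at vertex $k$. Let $(E_k\mid e_k)$ be the $r\times(r+1)$ matrix, with last column $e_k$, whose $(a,b)$ entry is
\begin{align*}
\si(y_n+x^{(k-1)}_a-x^{(k)}_b)\prod_{b'\ne b}\frac{\si(x^{(k-1)}_a-x^{(k)}_{b'})}{\si(x^{(k)}_b-x^{(k)}_{b'})}.
\end{align*}
Let $P_k$ be the diagonal matrix of the momenta of $x^{(k)}_1,\dotsc,x^{(k)}_r$. Up to nonzero row and column factors, the $r\times r$ matrix $(\{\ell_{in},\chi_k\})$ has columns
\begin{align*}
e_1,\quad E_1P_1e_2,\quad\dotsc,\quad E_1P_1\dotsm E_{r-1}P_{r-1}e_r.
\end{align*}
At a generic point of $Z$ we have $e_r\ne0$. For $k<r$ all maximal minors of $(E_k\mid e_k)$ are nonzero by \eqref{E:frob}, so $E_k^{-1}e_k$ has no zero entry. For generic $P_k$, the vector $P_k^{-1}E_k^{-1}e_k$ then avoids any given proper subspace. By descending induction on $k$, the vectors $e_k,E_kP_ke_{k+1},\dotsc$ are independent. So the matrix is invertible.

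By (c), these flows carry $Z$ onto a set containing an open subset of the phase space. By (a) and (b), $D$ vanishes there, a contradiction.
\end{proof}

The coefficients of $\sM_n(z)$ are theta functions of degree $n$ and norm $n\eta-\binom n2\h$. By Proposition~\ref{P:rank}, the quotient in Theorem~\ref{T:main}(2) is entire. It has degree $m=\min(n,r)$ and norm $n\eta-\binom m2\h$. This norm is not in $\Lambda$, so the first $m$ Taylor coefficients are coordinates on the space of such theta functions. This proves Theorem~\ref{T:main}(2).

\subsection{The staircase}
We return to the dimension vector \eqref{E:stair}.

\begin{prop}\label{P:dom}
Fix $x$ and $y$ such that the points $0,x_i,y_j$ are distinct modulo $\Lambda$. The matrix \eqref{E:f} has rank at most $r$. As a function of the inner variables and all the momenta, it is generically a submersion to the manifold of matrices of rank $r$.
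\end{prop}

\begin{proof}
\textit{Step 1: a factorization.} Let $Y_k(w)=\prod_b\si(w-x^{(k)}_b)$. For $0<k<r$, replace the momentum of $x^{(k)}_a$ by the coordinate
\begin{align*}
u^{(k)}_a=P_{x^{(k)}_a}\,Y_{k+1}(x^{(k)}_a)/Y_k'(x^{(k)}_a).
\end{align*}
By \eqref{E:zeta},
\begin{align*}
\omega(w,w';y):=\zeta(w-w')-\zeta(w)+\zeta(y)-\zeta(y-w')=\frac{\si(w-y)\si(w')}{\si(w)\si(w'-y)}\phi(w-w',y).
\end{align*}
The last fraction telescopes along a path, and we find
\begin{align}\label{E:chain}
f_{ij}=p_iq_j\sum_{\au\,:\,a_0=i,\ a_r=j}\ \prod_{k=1}^{r-1}u^{(k)}_{a_k}\,\omega(\sX^{(k-1)},\sX^{(k)};y_j).
\end{align}
Here $p_i$ and $q_j$ are $P_{x_i}$ and $P_{y_j}$ times nonzero functions of the variables $x^{(k)}_a$, and we use them as coordinates as well. For $r=1$ we are done, so let $r\ge2$.

Let $\epsilon_1,\dotsc,\epsilon_r$ be the standard row vectors. Define elliptic functions $v_r=\epsilon_r$ and
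\begin{align*}
v_k(w)=\epsilon_k+\sum_au^{(k)}_a\big(\zeta(w-x^{(k)}_a)-\zeta(w)\big)\,v_{k+1}(x^{(k)}_a).
\end{align*}
They are the rows of an upper unitriangular matrix $G(w)$. Let $g(y)$ be the last column of $G(y)^{-1}$. Then $v_rg(y)=1$, and for $k<r$,
\begin{align*}
v_k(w)g(y)=(v_k(w)-v_k(y))g(y)=\sum_au^{(k)}_a\,\omega(w,x^{(k)}_a;y)\,v_{k+1}(x^{(k)}_a)g(y).
\end{align*}
So $f_{ij}=b_ia_j$ with $b_i=p_iv_1(x_i)$ and $a_j=q_jg(y_j)$, and $f$ has rank at most $r$.

\textit{Step 2: a flag of bundles.} Take generic values of the coordinates. For $0<k<r$ let $\Omega_k=v_1\wedge\dotsb\wedge v_k$. It has no zeros, since one of its coordinates is $1$. For $m<k$ it is regular at $x^{(m)}_a$, where the residue of $v_m$ is proportional to the value of $v_{m+1}$. It has a simple pole at each $x^{(k)}_a$. At $w=0$ the matrix $G$ has a simple pole, and the superdiagonal entries $-\sum_au^{(m)}_a$ of its residue are nonzero. So $\Omega_k$ has a pole of order exactly $k$ there. Its polar divisor
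\begin{align*}
D_k=\sum_a[x^{(k)}_a]+k[0]
\end{align*}
has degree $N$, by the choice \eqref{E:stair}.

Thus $v_1,\dotsc,v_k$ span a subbundle $\cV_k$ of the trivial bundle $\cV_r=\cO^r$ on $\C/\Lambda$, with determinant $\cO(-D_k)$. It varies holomorphically with the coordinates. Put $D_0=\sum[x_i]$, $D_r=\sum[y_j]$ and $\cM_k=\cO(D_{k-1}-D_k)$. The successive quotients of the flag $\cV_\bullet$ are
\begin{align*}
\cM_1(-D_0),\quad\cM_2,\quad\dotsc,\quad\cM_{r-1},\quad\cM_r(D_r).
\end{align*}
The $\cM_k$ have degree zero. By genericity they are nontrivial and pairwise nonisomorphic.

A constant functional killing all $b_i$ gives a map $\cM_1\to\cO$, which must vanish. It then gives maps to $\cO$ from each later quotient in turn, and these vanish too. So the $b_i$ span. Dually, a constant row vector killing all $a_j$ gives sections of $\cM_r,\dotsc,\cM_2,\cM_1(-D_0)$ in turn, so it is zero. Hence the $a_j$ span, and $f$ has rank $r$.

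\textit{Step 3: the flag is rigid.} Let $\delta$ be a tangent vector with $\delta f=0$. By Step 2 there is a constant $r\times r$ matrix $\xi$ with $\delta b_i=b_i\xi$ and $\delta a_j=-\xi a_j$. The rule $v\mapsto\delta v-v\xi$ defines holomorphic bundle maps $X_k:\cV_k\to\cO^r/\cV_k$, compatible with the inclusions in the flag. The map $X_1$ vanishes on $D_0$, and $X_{r-1}$ vanishes on $D_r$.

Suppose that some $X_k\ne0$. Choose $k$ minimal, and then $l>k$ minimal such that the image of $X_k$ lies in $\cV_l/\cV_k$. We get a nonzero map from the $k$th quotient of the flag to the $l$th. It vanishes on $D_0$ if $k=1$, and on $D_r$ if $l=r$. It is therefore a nonzero map $\cM_k\to\cM_l$, which is impossible. So all $X_k$ vanish, and
\begin{align}\label{E:dOmega}
\delta\Omega_k=\Omega_k\xi+\lambda_k\Omega_k
\end{align}
for meromorphic functions $\lambda_k(w)$, where $\xi$ acts as a derivation.

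\textit{Step 4: the kernel.} Since $\delta\Omega_k$ has a pole of order at most $k$ at $0$, the function $\lambda_k$ is regular there. We show by descending induction on $k$ that $\xi_{k+1,m}=0$ for $m\le k$. Given this for larger $k$, the coefficient of $\epsilon_1\wedge\dotsb\wedge\epsilon_k$ in \eqref{E:dOmega} reads
\begin{align*}
-\lambda_k=\sum_{m\le k}\xi_{mm}+\sum_{m\le k}\pm\,\xi_{k+1,m}\Delta_m.
\end{align*}
Here $\Delta_m$ is the minor of $G$ on rows $1,\dotsc,k$ and columns $\{1,\dotsc,k+1\}\setminus\{m\}$. It has a pole of order exactly $k+1-m$ at $0$. These orders are distinct and positive, which completes the induction.

Thus $\xi$ is upper triangular and each $\lambda_k$ is constant. By \eqref{E:dOmega}, $\delta\Omega_k$ has no double pole at $x^{(k)}_a$, so $\delta x^{(k)}_a=0$. The coefficient of $\epsilon_1\wedge\dotsb\wedge\epsilon_{k-1}\wedge\epsilon_{k+1}$ gives
\begin{align*}
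\delta G_{k,k+1}=\mu_kG_{k,k+1}+\xi_{k,k+1},\qquad\mu_k=\xi_{k+1,k+1}-\xi_{kk}.
\end{align*}
Taking residues, $\delta u^{(k)}_a=\mu_ku^{(k)}_a$. Since all $f_{ij}\ne0$, \eqref{E:chain} now gives $\delta p_i/p_i+\delta q_j/q_j=-\sum_k\mu_k$ for all $i,j$. So the kernel has dimension at most $r$. There are $2d$ coordinates, and $2d-r=2Nr-r^2$ is the dimension of the target.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:flat}]
Let $\cA'$ be the algebra with the stated presentation, graded by degree in the $\st_{ij}$. It surjects onto $\cA$ by Propositions~\ref{P:RLL} and~\ref{P:rank}. Let $S$ be the quotient of $\cR_0[f_{ij}]$ by the minors of size $r+1$. Modulo $\h$, the relations say that the generators commute and that these minors vanish. So we have surjections $S\to\cA'/\h\cA'\to\cA/\h\cA$.

The minors generate the prime ideal of the variety of matrices of rank at most $r$. By Proposition~\ref{P:dom}, the composite of our surjections with the symbol map is therefore injective. Hence both are isomorphisms. Each graded piece of $\cA$ is finitely generated and torsion-free over $\cR$, so it is free. By Nakayama's lemma, the kernel of $\cA'\to\cA$ vanishes in each degree.
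\end{proof}

\subsection{The classical limit}
The terms of order $\h$ in \eqref{E:R1} and \eqref{E:R2} give, for $i\ne k$ and $j\ne l$,
\begin{gather*}
\{t_{ij},t_{kj}\}=0,\qquad\{t_{ij},t_{il}\}=-2\zeta(y_{jl})t_{ij}t_{il},\\
\{t_{ij},t_{kl}\}=(\zeta(x_{ik})-\zeta(y_{jl}))t_{ij}t_{kl}-\phi(x_{ik},y_{jl})t_{il}t_{kj}.
\end{gather*}
Consider the flow $\dot F=\{\sum_kt_{kk},F\}$ before closure. We have $\dot x_i=\dot y_i=t_{ii}$, so it preserves the locus $y_i=x_i+\eta$. On this locus it projects to the flow of the symbol of $\sH$, with $P_{x_i}P_{y_i}$ as the momentum of $x_i$. The projection changes $f$ only by a diagonal conjugation.

Put $\psi_i=\sum_{k\ne i}\zeta(x_{ki})t_{kk}$. On the locus we have $f_{ii}=t_{ii}$ and
\begin{align*}
\dot t_{ij}=(\psi_i-\psi_j)t_{ij}+\zeta(x_{ji})(t_{ii}-t_{jj})t_{ij}-\sum_{k\ne i,j}\phi(x_{ki},x_{kj})t_{ik}t_{kj},
\end{align*}
where the middle term is omitted if $i=j$. Identity \eqref{E:zeta}, with $(a,b,c)=(x_{jk},x_{ik},x_{ki}+\eta)$, reads
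\begin{align*}
V(x_{jk})-V(x_{ki})=-\phi(x_{ki},x_{kj})\frac{\si(\eta)\si(x_{ji}+\eta)}{\si(x_{ki}+\eta)\si(x_{jk}+\eta)}.
\end{align*}
Since $f_{ij}=\si(x_{ji}+\eta)t_{ij}/\si(\eta)$, we obtain, with the same convention for $i=j$,
\begin{align*}
\dot f_{ij}=(\psi_i-\psi_j)f_{ij}+V(x_{ji})(f_{ii}-f_{jj})f_{ij}+\sum_{k\ne i,j}\big(V(x_{jk})-V(x_{ki})\big)f_{ik}f_{kj}.
\end{align*}
The first term is an infinitesimal diagonal conjugation, and the rest is \eqref{E:KZ}.

On the same locus the symbol of $\sL_{ij}(z)$ is $-\si(\eta)\si(z)L_{ij}(z)$, and the symbol of a quantum minor is the ordinary minor. Together with Proposition~\ref{P:dom}, this proves Theorem~\ref{T:main}(3).

\subsection{Independence}
By part (3), the symbols of the $\sM_{n,p}$ are related to the pullbacks of the $I_{n,m}$ by a constant invertible triangular matrix. As $\Phi$ is generically a submersion, it remains to see that the $I_{n,m}$ are independent on $\cP_{N,r}$. This goes back to \cite[\S3]{KZ}, and we give a direct argument.

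Let $f'$ have rank at most $r$, with all $f'_{i,i+1}\ne0$. Put
\begin{align*}
f=\varepsilon f',\qquad x_i-x_{i+1}=\eta+\varepsilon f'_{i,i+1},\qquad z=\varepsilon s.
\end{align*}
By our assumption on $\eta$, the matrix $L(z)$ tends to $U+f'/s$ as $\varepsilon\to0$, where $U_{ij}=\delta_{j,i+1}$. So $\varepsilon^{-m}I_{n,m}$ tends locally uniformly to the polynomial
\begin{align*}
Q_{n,m}(f')=[s^{-m}]\tr\wedge^n(U+f'/s).
\end{align*}
It suffices to show that the $Q_{n,m}$ are algebraically independent on the irreducible variety of matrices of rank at most $r$.

Restrict them to lower triangular matrices supported in the first $r$ columns. Expanding principal minors in cycles, $Q_{n,m}$ becomes a signed sum of monomials $f'_{j_1i_1}\dotsm f'_{j_mi_m}$. The sum is over families of $m$ disjoint intervals $[i_l,j_l]$ of total size $n$, with all $i_l\le r$. The unique monomial with the least sum of column indices is
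\begin{align*}
f'_{11}f'_{22}\dotsm f'_{m-1,m-1}\,f'_{nm}.
\end{align*}
These $d$ monomials have linearly independent exponent vectors. Hence the $Q_{n,m}$ are algebraically independent, and the proof of Theorem~\ref{T:main} is complete. \qed

\end{document}
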